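\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\JJ}{\mathbb J}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Vortex filaments with well-prepared data]
{The vortex filament conjecture for the Gross--Pitaevskii equation with arbitrary well-prepared data}
\author{Claude}
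\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the vortex filament conjecture for the Gross--Pitaevskii equation for all well-prepared initial data and in every dimension $n\geq3$. If the initial vorticity concentrates on a closed submanifold of codimension two, with no excess energy at leading order, then vorticity and energy follow the binormal (skew mean curvature) flow for as long as that flow is smooth and embedded. Several components and higher multiplicities are allowed. The result follows from a Lipschitz stability estimate in a weak norm, whose remainder $O(|\log\epsilon|^{-1})$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$, $0<\epsilon<1$ and $\Lambda=\Lambda_\epsilon:=|\log\epsilon|$. We study the Gross--Pitaevskii equation
\begin{equation}\label{gp}
 \Lambda\, i\partial_tu+\Delta u+\frac1{\epsilon^2}(1-|u|^2)u=0,
 \qquad (x,t)\in\R^n\times[0,T].
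\end{equation}
The vortices of a solution are sets of codimension two around which its phase winds. The vortex filament conjecture asserts that, as $\epsilon\to0$, they move by
\begin{equation}\label{smcf}
 \partial_tF=\JJ H,
\end{equation}
where $H$ is the mean curvature vector and $\JJ$ is the rotation through $\pi/2$ in the normal plane. For $n=3$ this is the binormal flow $\partial_t\gamma=\partial_s\gamma\times\partial_{ss}\gamma$. In general it is called the skew mean curvature flow.

The conjecture has two forms. The constructive form asks for \emph{some} family of solutions following a given flow. The stronger form asks that \emph{every} solution do so, provided its initial vorticity concentrates on the initial submanifold with the least possible energy at leading order. Jerrard \cite{J02} proved the stronger form for round spheres of multiplicity one, and obtained conditional results for other data. Del Pino, Juneman, Musso and Wei \cite{DJMW} recently proved the constructive form for one closed curve in $\R^3$, with the rate $\Lambda^{-1}$. They leave open the motion of filaments for general data.

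In this paper we prove the stronger form, for all smooth closed embedded flows and in all dimensions. When the excess energy is bounded and the initial error is $O(\Lambda^{-1})$, the rate is again $\Lambda^{-1}$.

\subsection{Setup and statement of the main result}

Put
\[
 p_\epsilon(u)=\frac{(1-|u|^2)^2}{4\epsilon^2},\quad
 e_\epsilon(u)=\frac12|\nabla u|^2+p_\epsilon(u),\quad
 E_\epsilon(u)=\int_{\R^n}e_\epsilon(u).
\]
The current, the Jacobian and the kinetic stress are
\[
 j(u)=\im(\bar u\nabla u),\quad
 (Ju)_{kl}=\im(\overline{\partial_ku}\,\partial_lu),\quad
 M(u)_{kl}=\re(\overline{\partial_ku}\,\partial_lu).
\]
Thus $Ju=\frac12dj(u)$. We sum over repeated indices and write $A:B=A_{kl}B_{kl}$. For a field $\Omega$ of real antisymmetric matrices, set
\[
 \langle\Omega,Ju\rangle=\frac12\int_{\R^n}\Omega:Ju,
 \qquad (V_\Omega)_l=\partial_k\Omega_{lk}.
\]
Then $\dv V_\Omega=0$, and $\langle\Omega,Ju\rangle=\frac12\int V_\Omega\cdot j(u)$ if $\Omega$ has compact support.

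Equation \eqref{gp} is energy-supercritical for $n\geq5$, so we use a wide class of solutions. A \emph{dissipative solution} with finite-energy datum $u_0$ is a distributional solution $u\in C([0,T];L^2_{\rm loc})$ with $u(0)=u_0$ and the following property. There is a measurable family $\mathsf D_t$ of measures with values in the nonnegative symmetric matrices such that
\begin{gather}
 E_\epsilon(u(t))+\tfrac12\tr\mathsf D_t(\R^n)\leq E_\epsilon(u_0)
 \quad\text{for a.e. }t,\label{energyineq}\\
 \frac d{dt}\langle\Phi,Ju\rangle=\langle\partial_t\Phi,Ju\rangle
 +\frac1\Lambda\int_{\R^n}\nabla V_\Phi:\big(M(u)\,dx+d\mathsf D_t\big)
 \label{vorticityeq}
\end{gather}
in $\mathscr D'(0,T)$, for every antisymmetric $\Phi\in C_c^\infty(\R^n\times[0,T])$. For $n=3$, the unique finite-energy solution of \cite{G06} is dissipative with $\mathsf D=0$. So is any smooth solution of finite, nonincreasing energy in any dimension; see Lemma~\ref{solutions}.

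We next fix the geometric notation. Put $m=n-2$. Let $\Gamma\subset\R^n$ be a smooth closed oriented embedded $m$-manifold, not necessarily connected, of volume $|\Gamma|$. Let $(\nu_1,\nu_2)$ be a local orthonormal normal frame which completes a positive tangent basis to a positive basis of $\R^n$. Then $\JJ\nu_1=\nu_2$ and $\JJ\nu_2=-\nu_1$, and we set $\JJ=0$ on tangent vectors. Define
\[
 \omega=\nu_1\nu_2^T-\nu_2\nu_1^T,\qquad
 \langle\Omega,\cur\Gamma\rangle=\frac12\int_\Gamma\Omega:\omega\,d\mathcal H^m .
\]
A \emph{smooth embedded flow} is a family $\Gamma_t=F(\Gamma_0,t)$ of such manifolds, $0\leq t\leq T$, where $F$ is a smooth solution of \eqref{smcf} and each $F(\cdot,t)$ is an embedding. One exists for a positive time from every $\Gamma_0$ \cite{Song}. It preserves the volume element, because $\JJ H\cdot H=0$. A \emph{multiplicity} $\vartheta$ assigns a fixed positive integer to each component. The associated Biot--Savart field is
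\[
 j_\Gamma(x,t)=\frac{2\pi}{|S^{n-1}|}\int_{\Gamma_t}
 \frac{\JJ(x')(x-x')}{|x-x'|^n}\,\vartheta\,d\mathcal H^m(x').
\]

Finally, $\|\cdot\|_{C^k}$ denotes the supremum over $\R^n$ of the derivatives of order at most $k$. We write $\|\mu\|_{\rm w}$ for the supremum of $|\langle\phi,\mu\rangle|$ over smooth test fields, scalar or antisymmetric as appropriate, with $\|\phi\|_{C^{n+12}}\leq1$. The index is not optimised. We write $\|\mu\|_{\rm in}$ for the supremum over smooth $\phi$ with $\|\phi\|_{C^2}\leq1$ supported within distance one of $\Gamma_0$.

\begin{theorem}\label{main}
Let $n\geq3$, and let $(\Gamma_t)_{0\leq t\leq T}$ be a smooth embedded flow with multiplicity $\vartheta$. There are $C,\epsilon_0>0$ with the following property. Let $0<\epsilon<\epsilon_0$ and $0\leq\eta\leq1$, and let $u$ be a dissipative solution of \eqref{gp} whose datum satisfies
\begin{equation}\label{hyp}
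 \frac{E_\epsilon(u_0)}\Lambda\leq\pi\int_{\Gamma_0}\vartheta\,d\mathcal H^m+\eta,
 \qquad
 \big\|Ju_0-\pi\vartheta\cur{\Gamma_0}\big\|_{\rm in}\leq\eta .
\end{equation}
Then, for every $t\in[0,T]$,
\begin{gather}
 \big\|Ju(t)-\pi\vartheta\cur{\Gamma_t}\big\|_{\rm w}
 +\Big\|\frac{e_\epsilon(u(t))}\Lambda-\pi\vartheta\,\mathcal H^m|_{\Gamma_t}\Big\|_{\rm w}
 \leq C\Big(\eta+\frac1\Lambda\Big),\label{mainrate}\\
 \int_{\R^n}\Big\{\min\{\dist(x,\Gamma_t)^2,1\}\,|\nabla u(t)|^2+p_\epsilon(u(t))\Big\}\,dx
 \leq C(1+\eta\Lambda).\label{mainlocal}
\end{gather}
Moreover, for every $\phi\in C_c^\infty(\R^n\times(0,T);\R^n)$,
\begin{equation}\label{mainBS}
 \Big|\iint\big(j(u)-j_\Gamma\big)\cdot\phi\,dx\,dt\Big|
 \leq C_\phi\Big(\eta+\frac1\Lambda\Big).
\end{equation}
\end{theorem}

A family of data $u_{0,\epsilon}$ is \emph{well prepared} if, as $\epsilon\to0$,
\begin{equation}\label{wp}
 Ju_{0,\epsilon}\to\pi\vartheta\cur{\Gamma_0}\ \text{ in }\mathscr D'(\R^n),
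 \qquad
 \limsup_{\epsilon\to0}\frac{E_\epsilon(u_{0,\epsilon})}{\Lambda}
 \leq\pi\int_{\Gamma_0}\vartheta\,d\mathcal H^m .
\end{equation}
Both forms of the conjecture follow from Theorem~\ref{main}.

\begin{theorem}\label{conjecture}
Let $(\Gamma_t)$ and $\vartheta$ be as in Theorem~\ref{main}.

\textup{(a)} For every family of dissipative solutions $u_\epsilon$ with well-prepared data, the left-hand side of \eqref{mainrate} tends to zero uniformly on $[0,T]$, and $j(u_\epsilon)\to j_\Gamma$ in distributions.

\textup{(b)} If $\vartheta=1$, there are dissipative solutions with data in $1+C_c^\infty(\R^n)$ such that
\begin{equation}\label{gooddata}
 E_\epsilon(u_{0,\epsilon})\leq\pi|\Gamma_0|\Lambda+C,\qquad
 |\langle\Omega,Ju_{0,\epsilon}-\pi\cur{\Gamma_0}\rangle|\leq C\epsilon\|\Omega\|_{C^1}
\end{equation}
for all $\Omega$. They satisfy \eqref{hyp} with $\eta=C/\Lambda$.
\end{theorem}

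Neither the rate nor the energy hypothesis can be improved.

\begin{theorem}\label{sharp}
Let $n\geq3$ and $\vartheta=1$.

\textup{(a)} There are a flow of round spheres and solutions $u_\epsilon$ satisfying \eqref{hyp} with $\eta=O(\epsilon)$ for which
\[
 \limsup_{\epsilon\to0}\ \Lambda\sup_{0\leq t\leq T}\big\|Ju_\epsilon(t)-\pi\cur{\Gamma_t}\big\|_{\rm w}>0 .
\]

\textup{(b)} For every smooth embedded flow and every $\eta>0$, there are $\epsilon_i\to0$ and solutions $u_i$ with $Ju_i(0)\to\pi\cur{\Gamma_0}$ and $E_{\epsilon_i}(u_i(0))\leq(\pi|\Gamma_0|+\eta)\Lambda_{\epsilon_i}$, such that $Ju_i(t)$ converges to $\pi\cur{\Gamma_t}$ in distributions for no $t\in(0,T]$.
\end{theorem}

Theorem~\ref{main} does not reproduce the pointwise description of the zero set and the core obtained in \cite{DJMW} for the solutions constructed there. No such description holds under \eqref{hyp}. Indeed, the data in \eqref{gooddata} can be made to vanish on any ball of radius $\epsilon$ at an energy cost $O(\epsilon^m)$. We also make no claim after the first self-intersection. At that time reconnection is expected, and weak solutions of the limit equation need not be unique \cite{JS15}.

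\subsection{Related literature}
\leavevmode\par\medskip
\noindent\textit{Vortex dynamics for the Gross--Pitaevskii equation.}
In the plane, the point vortex law for well-prepared data goes back to \cite{CJ,LX}. In higher dimensions, the known results other than \cite{DJMW,J02} include travelling rings \cite{BOS}, leapfrogging rings \cite{JS18}, nearly parallel filaments \cite{JS21} and filaments of small curvature \cite{Zh}. Serfaty \cite{Ser} used a modulated energy to derive the Euler equations in a regime with many vortices.

\medskip
\noindent\textit{Weak--strong stability.}
Jerrard and Smets \cite{JS15} compared a weak binormal flow with a smooth one by testing it against a cut-off extension of the unit tangent. Our relative energy is a diffuse version of their functional. Jerrard and Seis \cite{JSe} used their estimate for the Euler equations, assuming that the vorticity stays concentrated. For a parabolic analogue in codimension one, see \cite{FLS}. What we add is a second-order correction of the test field, which removes any need to identify the limiting stress.

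\medskip
\noindent\textit{Lower bounds for the energy.}
The Jacobian estimates are due to Jerrard and Soner \cite{JSo}; see also \cite{ABO}. Their directional refinement is the product estimate of Sandier and Serfaty \cite{SS}. Quantitative forms of these bounds appear in \cite{Rom,Ser}. They rest on the ball construction of \cite{J99,San}. We need a version whose remainder is bounded and linear in the energy, and we prove it by averaging over circles. That argument is modelled on the decomposition of the Coulomb kernel into balls by Fefferman and de la Llave \cite{FdL}. The use of the potential to absorb the deviation of $|u|$ from one is classical \cite{BMR}.

\section{Overview of the proof}\label{overview}

\subsection{A Hermitian formulation}

It is useful to treat stress and vorticity together. Write a field of Hermitian matrices as $A=S-i\Omega$, with $S$ real symmetric and $\Omega$ real antisymmetric, and define
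\[
 \I[A]=\frac1{2\Lambda}\int_{\R^n}S:M(u)-\langle\Omega,Ju\rangle .
\]
When $\mathsf D=0$, identity \eqref{vorticityeq} reads
\begin{equation}\label{Qdef}
 \frac d{dt}\langle\Phi,Ju\rangle=\I[\mathsf Q\Phi],\qquad
 \mathsf Q\Phi:=\nabla V_\Phi+(\nabla V_\Phi)^T+i\partial_t\Phi .
\end{equation}
For a complex vector field $\zeta=X+iY$, with conjugate transpose $\zeta^*$,
\begin{equation}\label{rankone}
 \I[\zeta\zeta^*]=\int_{\R^n}\Big\{\frac{|X\cdot\nabla u|^2+|Y\cdot\nabla u|^2}{2\Lambda}-(Ju)_{kl}X_kY_l\Big\}.
\end{equation}
The product estimate says that \eqref{rankone} is asymptotically nonnegative. Thus $\I$ behaves like a positive functional, although stress and vorticity live on different scales. Section~\ref{productsection} proves the form of this fact that we need.

\subsection{The relative energy}

We use $E_\epsilon(u)/\Lambda-\langle\Phi^0,Ju\rangle$, where $\Phi^0$ extends $\omega$. Up to the potential term this is $\I[I-i\Phi^0]$. Put $\nu=\nu_1+i\nu_2$. On $\Gamma_t$ the matrix $I-i\omega$ is nonnegative, with kernel spanned by $\bar\nu$. Section~\ref{relativesection} shows that the relative energy bounds $\I[A]$ \emph{linearly} whenever $A\bar\nu$ vanishes on $\Gamma_t$ and $\bar\nu^*A\bar\nu$ vanishes to second order there.

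\subsection{Adapted test fields}

We must arrange that $\mathsf Q\Phi^0$ has these properties, up to terms which $\I$ does not see. The obstacle is the anisotropic part of the stress in the normal plane. It is only bounded by the square root of the relative energy (compare \cite{KS}), which is too weak for Gronwall's inequality. Its coefficient is the trace-free normal strain of $V_{\Phi^0}$. In Section~\ref{testsection} we cancel this coefficient by choosing the trace-free normal Hessian of $\Phi^0$. The trace of the Hessian remains free and provides coercivity. The other conditions follow from \eqref{smcf}.

The same construction applies to any solution of the linearised flow. In Section~\ref{fullsection} this yields the rate $\Lambda^{-1}$ by duality. Section~\ref{datasection} proves Theorems~\ref{conjecture} and~\ref{sharp}.

\section{A product estimate with bounded remainder}\label{productsection}

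The goal of this section is the lower bound for \eqref{rankone} in Corollary~\ref{product}. We first work in the plane and then slice.

\subsection{Degrees on circles}

Let $U\subset\R^2$ be open and let $u:U\to\mathbb C$ be smooth. Write $E=\int_Ue_\epsilon(u)$, $W=\int_Up_\epsilon(u)$, $j=j(u)$ and $J=(Ju)_{12}$, and assume $E<\infty$. Put
\[
 \rho=|u|,\qquad\tilde\rho=\max\{\rho,\tfrac12\},\qquad
 \hat\jmath=j(u/\tilde\rho)=j/\tilde\rho^2,\qquad \hat J=\tfrac12\curl\hat\jmath .
\]
Thus $\hat J$ is the Jacobian of $u/\tilde\rho$. Since $|\nabla(u/\tilde\rho)|\leq2|\nabla u|$ and $|\nabla u|^2=|\nabla\rho|^2+|j|^2/\rho^2$, we have almost everywhere
\begin{equation}\label{pointwise}
\begin{gathered}
 |\hat J|\leq2|\nabla u|^2,\qquad
 |\nabla\rho|^2+\tilde\rho^2|\hat\jmath|^2\leq|\nabla u|^2,\\
 |j-\hat\jmath|\leq2|1-\rho^2||\nabla u|\leq C\epsilon\, e_\epsilon(u).
\end{gathered}
\end{equation}

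Let $k_r=\mathbf 1_{B_r}/(\pi r^2)$. When $\overline{B_r(z)}\subset U$, define
\[
 w_r(z)=r^2(k_r*\hat J)(z)=\frac1\pi\int_{B_r(z)}\hat J .
\]
Let $\beta_r(z)=1$ if $\rho<\frac12$ somewhere on $\partial B_r(z)$, and $\beta_r(z)=0$ otherwise. If $\beta_r(z)=0$, then $w_r(z)$ is the degree of $u$ on that circle, hence an integer. The one-dimensional Sobolev inequality, applied to $(1-\rho)_+$, gives
\begin{equation}\label{bad}
 \beta_r(z)\leq C\epsilon\int_{\partial B_r(z)}\big(|\nabla\rho|^2+p_\epsilon(u)\big)\,d\mathcal H^1
 \qquad\text{for }r\geq\epsilon .
\end{equation}

We need three bounds for $k_r$. The measure $\nabla k_r$ has mass $2/r$, so
\begin{equation}\label{young}
 \|\nabla k_r*s\|_p\leq2r^{-1}\|s\|_p,\qquad1\leq p\leq\infty .
\end{equation}
Next, $|\xi|\hat k_r(\xi)=2r^{-1}\mathsf B_1(r|\xi|)$, where $\mathsf B_0,\mathsf B_1$ are the Bessel functions of the first kind. The identity $(\mathsf B_0^2+\mathsf B_1^2)'=-2\mathsf B_1^2/s$ gives $\int_0^\infty\mathsf B_1(s)^2\,ds/s=\frac12$. Plancherel's theorem and the Cauchy--Schwarz inequality in $r$ therefore give
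\begin{gather}
 \int_0^\infty\|k_r*\curl v\|_2^2\,r\,dr\leq2\|v\|_2^2,\label{square}\\
 \Big\|\nabla\int k_r*s_r\,\frac{dr}r\Big\|_2^2\leq2\int\|s_r\|_2^2\,\frac{dr}{r^3},\label{dualsquare}
\end{gather}
for vector fields $v$ and families of functions $s_r$ in $L^2(\R^2)$. The constant in \eqref{dualsquare} is essential below.

We begin with a Jacobian estimate of the type proved in \cite{JSo}.

\begin{lemma}\label{crude}
If $g$ is Lipschitz with compact support and $\dist(\supp g,\R^2\setminus U)>\sqrt\epsilon$, then
\[
 \Big|\int g\hat J\Big|+\Big|\int gJ\Big|
 \leq C\Big(\frac{\|g\|_\infty}\Lambda+\sqrt\epsilon\,\|\nabla g\|_\infty\Big)E .
\]
\end{lemma}

\begin{proof}
By integrality, $|w_r|\leq w_r^2+\beta_r$. Apply \eqref{square} to $v=\hat\jmath\,\mathbf 1_U$, and integrate \eqref{bad} in $z$. This gives
\[
 \int_\epsilon^{\sqrt\epsilon}\|k_r*\hat J\|_{L^1(\supp g)}\frac{dr}r
 \leq\frac12\int_U|\hat\jmath|^2+C\epsilon E\int_\epsilon^\infty\frac{dr}{r^2}\leq CE .
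\]
Hence $\|k_r*\hat J\|_{L^1(\supp g)}\leq CE/\Lambda$ for some $r\leq\sqrt\epsilon$. For this $r$, write
\[
 \int g\hat J=\int g\,(k_r*\hat J)+\int(g-k_r*g)\hat J .
\]
The last term is at most $Cr\|\nabla g\|_\infty E$. Finally, \eqref{pointwise} and an integration by parts give
\begin{equation}\label{JJhat}
 \Big|\int g(J-\hat J)\Big|\leq C\epsilon\|\nabla g\|_\infty E .
\end{equation}
This proves the lemma.
\end{proof}

\subsection{The weighted planar inequality}

\begin{proposition}\label{planar}
Let $0<b\leq1$ and $\kappa>0$. There are $C,\epsilon_0>0$, depending only on $b$ and $\kappa$, such that for $\epsilon<\epsilon_0$
\begin{equation}\label{planarineq}
 \Lambda\int\psi^2J\leq\frac12\int\psi^2|\nabla u|^2+\kappa W+\frac{CE}\Lambda
\end{equation}
whenever $\psi\in C_c^2(U)$, $\|\psi\|_{C^2}\leq1$ and $\dist(\supp\psi,\R^2\setminus U)>2b$.
\end{proposition}

\begin{proof}
Let $L\geq1$ be chosen at the end, put $r_0=L\epsilon$, and assume $r_0,\sqrt\epsilon<b$. All integrals in $r$ are over $[r_0,b]$. Constants denoted by $C$ in this proof do not depend on $L$. Define
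\[
 \sigma_r=\mathbf 1_{\{|\psi|>2r,\ w_r>1/2\}},\qquad
 n_r=r^{-2}\|\psi\sigma_r\|_2^2,\qquad \delta_r=(r_0/r)^{1/2},
\]
\[
 g=\int k_r*(\psi\sigma_r)\frac{dr}r,\qquad g_0=\int k_r*\sigma_r\frac{dr}r .
\]
Note that $\delta_r\leq1$ and $\int\delta_r\,dr/r\leq2$. We shall test $\hat J$ against $\psi g$.

\smallskip
\noindent\emph{Bounds for the test function.}
If $|\psi(z)|>2r$, then
\begin{equation}\label{comparable}
 |\psi(x)|\geq\tfrac12|\psi(z)|\qquad\text{for }|x-z|\leq r .
\end{equation}
Hence $|g|\leq2|\psi|g_0$, and the Lipschitz function $g$ is supported in $\{|\psi|\geq r_0\}$. By Lemma~\ref{crude} and \eqref{young},
\[
 \|\sigma_r\|_2^2\leq2\int\sigma_rw_r=2r^2\int(k_r*\sigma_r)\hat J
 \leq C\Big(\frac{r^2}\Lambda+r\sqrt\epsilon\Big)E\leq\frac{CrE}\Lambda .
\]
Minkowski's inequality gives $\|g_0\|_2^2\leq CE/\Lambda$.

Write $\nabla(\psi g)=\psi Z$ with $Z=\nabla g+g\nabla\psi/\psi$. Integrating the cross term by parts and using \eqref{dualsquare}, we find
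\begin{equation}\label{Zbound}
 \int|Z|^2=\int|\nabla g|^2+\int g^2\Big(\frac{2|\nabla\psi|^2}{\psi^2}-\frac{\Delta\psi}\psi\Big)
 \leq2\int n_r\frac{dr}r+\frac{CE}\Lambda .
\end{equation}
Also $\|\psi\sigma_r\|_4^4\leq r^2n_r$. By \eqref{young} and H\"older's inequality,
\[
 \|\nabla g\|_4\leq2r_0^{-1/2}\int\delta_rn_r^{1/4}\frac{dr}r
 \leq Cr_0^{-1/2}\Big(\int\delta_rn_r\frac{dr}r\Big)^{1/4}.
\]
Since $\|1-\rho^2\|_{L^2(U)}=2\epsilon W^{1/2}$, Young's inequality yields
\[
 4\int|1-\rho^2||\nabla g|^2\leq\int\delta_rn_r\frac{dr}r+\frac{CW}{L^2}.
\]
We have $\tilde\rho^{-2}\leq1+\min\{3,4|1-\rho^2|\}$ and $|Z|^2\leq2|\nabla g|^2+Cg_0^2$. Together with \eqref{Zbound}, these give
\[
 \frac12\int\frac{|Z|^2}{\tilde\rho^2}
 \leq\int(1+\delta_r)n_r\frac{dr}r+\frac{CW}{L^2}+\frac{CE}\Lambda .
\]
As $2\int\psi g\hat J\leq\int|\psi||Z||\hat\jmath|$, we conclude that
\begin{equation}\label{upper}
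 2\int\psi g\hat J-\int(1+\delta_r)n_r\frac{dr}r
 \leq\frac12\int\psi^2\tilde\rho^2|\hat\jmath|^2+\frac{CW}{L^2}+\frac{CE}\Lambda .
\end{equation}

\smallskip
\noindent\emph{Two commutators.}
Consider
\[
 c_r=\psi\,k_r*(\psi\sigma_r)-k_r*(\psi^2\sigma_r),\qquad
 c_r'=k_r*(\psi^2\mathbf 1_{\{|\psi|>2r\}})-\psi^2 .
\]
Both functions are bounded by $Cr$ and have gradient bounded by $C$. For $c_r$ this follows from
$c_r(x)=\int k_r(x-z)(\psi(x)-\psi(z))(\psi\sigma_r)(z)\,dz$.
For $c_r'$, write $c_r'=(k_r*\psi^2-\psi^2)-k_r*(\psi^2\mathbf 1_{\{|\psi|\leq2r\}})$ and use \eqref{young}. Lemma~\ref{crude} gives
\begin{equation}\label{commutators}
 \int\Big(\Big|\int c_r\hat J\Big|+\Big|\int c_r'\hat J\Big|\Big)\frac{dr}r
 \leq C\Big(\frac1\Lambda+\sqrt\epsilon\,\Lambda\Big)E\leq\frac{CE}\Lambda .
\end{equation}
In particular, the left-hand side of \eqref{upper} equals
\begin{equation}\label{middle}
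 \iint\psi^2\sigma_r(2w_r-1-\delta_r)\,dz\,\frac{dr}{r^3}+O(E/\Lambda).
\end{equation}

\smallskip
\noindent\emph{Integrality.}
On $\{|\psi|>2r\}$ we claim that
\begin{equation}\label{integer}
 \sigma_r(2w_r-1-\delta_r)\geq(1-\delta_r)w_r-\beta_r .
\end{equation}
If $w_r>\frac12$, this says $(1+\delta_r)(w_r-1)\geq-\beta_r$. If $w_r\leq\frac12$, it says $(1-\delta_r)w_r\leq\beta_r$. Both statements are clear when $\beta_r=1$, and they follow from $w_r\in\mathbb Z$ when $\beta_r=0$.

By \eqref{bad} and \eqref{comparable},
\[
 \iint_{\{|\psi|>2r\}}\psi^2\beta_r\,dz\,\frac{dr}{r^3}
 \leq\frac CL\Big(\int\psi^2|\nabla\rho|^2+W\Big).
\]
By \eqref{commutators},
\[
 \iint_{\{|\psi|>2r\}}(1-\delta_r)\psi^2w_r\,dz\,\frac{dr}{r^3}
 =\Big(\int(1-\delta_r)\frac{dr}r\Big)\int\psi^2\hat J+O(E/\Lambda).
\]
The factor in parentheses is $\Lambda+O_{L,b}(1)$. Lemma~\ref{crude} and \eqref{JJhat} show that the right-hand side is $\Lambda\int\psi^2J+O_{L,b}(E/\Lambda)$. Inserting \eqref{integer} into \eqref{middle} and using \eqref{upper}, we obtain
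\[
 \Lambda\int\psi^2J\leq\int\psi^2\Big(\frac12\tilde\rho^2|\hat\jmath|^2+\frac CL|\nabla\rho|^2\Big)
 +\frac{CW}L+\frac{C_{L,b}E}\Lambda .
\]
Choose $L$ with $C/L\leq\min\{\frac12,\kappa\}$ and use \eqref{pointwise}.
\end{proof}

By mollification on a slightly smaller open set, \eqref{planarineq} and the estimate for $J$ in Lemma~\ref{crude} hold for every $u$ of finite energy on $U$.

\subsection{Slicing}

We return to $\R^n$, and from now on write $E=E_\epsilon(u)$ and $W=\int_{\R^n}p_\epsilon(u)$. A complex vector field $\zeta$ on an open set $\mathcal U\subset\R^n$ is a \emph{coordinate field} if
\[
 \zeta=(\partial_{y_1}\Psi+i\partial_{y_2}\Psi)\circ\Psi^{-1}
\]
for a smooth diffeomorphism $\Psi(y,s)$ from an open subset of $\R^2\times\R^m$ onto $\mathcal U$.

\begin{corollary}\label{product}
Let $\zeta$ be a coordinate field on $\mathcal U$, let $\mathcal K\subset\mathcal U$ be compact, and let $\kappa>0$. For small $\epsilon$, every $u$ of finite energy and every real $\psi\in C^2$ supported in $\mathcal K$,
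\begin{equation}\label{productineq}
 \I[\psi^2\zeta\zeta^*]\geq-\|\psi\|_{C^2}^2\Big(\frac{\kappa W}\Lambda+\frac{CE}{\Lambda^2}\Big).
\end{equation}
If $\zeta=e_k\pm ie_l$, where $e_k\neq e_l$ are standard basis vectors, no restriction on the support of $\psi$ is needed. Moreover,
\begin{equation}\label{crudeRn}
 |\langle\Omega,Ju\rangle|\leq C\|\Omega\|_{C^1}E/\Lambda .
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{planar} to $u\circ\Psi(\cdot,s)$, with a constant multiple of the weight $(\psi\circ\Psi)|\det D\Psi|^{1/2}$ and a suitably smaller $\kappa$. Take for $U$ the slice of a relatively compact neighbourhood of $\Psi^{-1}(\mathcal K)$. Integration in $s$ and \eqref{rankone} give \eqref{productineq}.

For $\zeta=e_k\pm ie_l$ take $U=\R^2$. The constants do not depend on the size of the support, and $|\nabla u|^2\in L^1$. We may therefore cut off $\psi$ at a large radius and pass to the limit. The same slicing, applied to Lemma~\ref{crude}, gives \eqref{crudeRn}.
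\end{proof}

The constants are uniform when $\Psi$ ranges over a smooth compact family. This gives uniformity in $t$ in the next section.

\section{Coercivity of the relative energy}\label{relativesection}

In this section $t$ is fixed, $\Gamma=\Gamma_t$, and $u$ is any map of finite energy. All constants are uniform for $t\in[0,T]$ and small $\epsilon$.

\subsection{The relative energy}

Let $d=\dist(\cdot,\Gamma)$. Fix a small $\delta\leq\frac12$ such that the nearest-point projection $\Pi$ is smooth on $\{d<2\delta\}$ for every $t$, and put $y=x-\Pi x$. Objects defined on $\Gamma$ are extended to this tube by composition with $\Pi$. This applies in particular to $\omega$, to $\nu=\nu_1+i\nu_2$, and to the tangential and normal projections $P^\top,P^\perp$. The matrix $\nu\nu^*=P^\perp-i\omega$ does not depend on the frame. For a local parametrisation $F(s)$ of $\Gamma$, we use the tubular chart
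\begin{equation}\label{chart}
 \Psi(y_1,y_2,s)=F(s)+y_1\nu_1(s)+y_2\nu_2(s).
\end{equation}
It shows that $\nu$ is a coordinate field. By a partition of unity $\sum\chi_i^2=1$, estimate \eqref{productineq} holds for $\zeta=\nu$ and all $\psi$ supported in $\{d\leq\delta\}$.

Let $f$ be the square of a smooth function of $(x,t)$, supported in $\{d\leq\delta\}$, with
\begin{equation}\label{fhyp}
 c\min\{d^2,1\}\leq1-f\leq Cd^2
\end{equation}
for some $c>0$. It will be chosen in Section~\ref{testsection}. Put
\begin{equation}\label{A0}
 \Phi^0=f\omega,\qquad A^0=I-i\Phi^0=(1-f)I+fP^\top+f\nu\nu^* .
\end{equation}

\begin{lemma}\label{basic}
For a sufficiently large constant $C_0$, the relative energy
\[
 \D=\D_t(u):=\frac E\Lambda-\langle\Phi^0,Ju\rangle+\frac{C_0E}{\Lambda^2}
\]
satisfies
\[
 \frac W\Lambda+\frac1\Lambda\int\big(\min\{d^2,1\}|\nabla u|^2+f|P^\top\nabla u|^2\big)
 +\big|\I[f\nu\nu^*]\big|+\frac E{\Lambda^2}\leq C\D .
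\]
\end{lemma}

\begin{proof}
By \eqref{A0},
\[
 \D=\frac W\Lambda+\frac1{2\Lambda}\int\big((1-f)|\nabla u|^2+f|P^\top\nabla u|^2\big)
 +\I[f\nu\nu^*]+\frac{C_0E}{\Lambda^2}.
\]
By \eqref{productineq}, $\I[f\nu\nu^*]+W/(2\Lambda)+C_1E/\Lambda^2\geq0$ for some $C_1$. Take $C_0=C_1+1$.
\end{proof}

In every case covered by \eqref{productineq}, we now have
\begin{equation}\label{positive}
 \I[\psi^2\zeta\zeta^*]\geq-C\|\psi\|_{C^2}^2\,\D .
\end{equation}

\subsection{Fields which annihilate the null direction}

\begin{proposition}\label{null}
Let $A$ be a Hermitian field such that, on $\Gamma$,
\begin{equation}\label{nullcond}
 A\bar\nu=0,\qquad \bar\nu^*(\partial_vA)\bar\nu=0\quad\text{for every normal vector }v .
\end{equation}
Then $|\I[A]|\leq C\|A\|_{C^4}\D$.
\end{proposition}

\begin{proof}
\emph{Fields vanishing to second order.}
Let $\psi$ be a fixed real function with $\|\psi\|_{C^2}<\infty$ which vanishes on $\Gamma$. We claim that
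\begin{equation}\label{secondorder}
 |\I[\psi^2B]|\leq C\|B\|_{C^2}\D\qquad\text{for every Hermitian field }B .
\end{equation}
For the real part of $B$ this follows from Lemma~\ref{basic}, since $|\psi|\leq C\min\{d,1\}$. For the imaginary part, let $a$ be real with $\|a\|_{C^2}\leq1$. Apply \eqref{positive} with $\zeta=e_k\pm ie_l$ and the weight $\psi\sqrt{2+a}$. This gives
\[
 \Big|\int\psi^2(2+a)(Ju)_{kl}\Big|\leq\frac C\Lambda\int\psi^2|\nabla u|^2+C\D\leq C\D .
\]
Subtracting the case $a=0$ proves \eqref{secondorder}.

This handles the part of $A$ away from $\Gamma$. By a partition of unity, it remains to work in the image $\mathcal U$ of a chart \eqref{chart}, with $|y|$ so small that $f\geq\frac12$.

\smallskip
\noindent\emph{Controlled fields.}
Call a smooth Hermitian field $B$ on $\mathcal U$ \emph{controlled} if, for each compact $\mathcal K\subset\mathcal U$,
\[
 |\I[aB]|\leq C\|a\|_{C^2}\D\qquad\text{for all real $a\in C^2$ supported in }\mathcal K .
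\]
Combinations of controlled fields with smooth real coefficients are controlled. Every smooth field of size $O(|y|^2)$ is controlled, by Taylor's formula and \eqref{secondorder} applied to cut-offs of $y_1$, $y_2$ and $y_1+y_2$. The field $\nu\nu^*$ is also controlled. Indeed, if $\|a\|_{C^2}\leq1$, then $4f\pm a$ is the square of a $C^2$ function, and \eqref{positive} gives $|\I[a\nu\nu^*]|\leq4\I[f\nu\nu^*]+C\D$.

We shall use the following rule.
\begin{itemize}
\item[(R)] If $\zeta_+,\zeta_-$ are coordinate fields on $\mathcal U$ and $\zeta_+\zeta_+^*+\zeta_-\zeta_-^*$ is controlled, then each $\zeta_\pm\zeta_\pm^*$ is controlled.
\end{itemize}
To prove it, take $\chi\in C_c^\infty(\mathcal U)$ equal to one on $\mathcal K$. Both numbers $\I[\chi^2\zeta_\pm\zeta_\pm^*]$ are at least $-C\D$, and their sum is at most $C\D$. So each is at most $C\D$. Now apply \eqref{positive} with the weights $\chi\sqrt{2+a}$ and $\chi\sqrt{2-a}$.

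\smallskip
\noindent\emph{The remaining generators.}
Let $\tau_k=(\partial_{s_k}\Psi)\circ\Psi^{-1}$, $1\leq k\leq m$, and write $[\alpha,\beta]=\alpha\beta^*+\beta\alpha^*$. We show that
\begin{equation}\label{generators}
 [c\tau_k,\tau_l],\qquad[c\tau_k,\nu],\qquad y_p[c\tau_k,\bar\nu],\qquad y_p[c\bar\nu,\nu]
\end{equation}
are controlled for $c\in\{1,i\}$ and $p\in\{1,2\}$.

Since $P^\perp\tau_k=O(|y|)$, Lemma~\ref{basic} gives $\Lambda^{-1}\int_{\mathcal K}|\tau_k\cdot\nabla u|^2\leq C\D$. By the Cauchy--Schwarz inequality, the real fields $[\tau_k,\tau_l]$ and $y_p[\tau_k,v]$, with $v$ smooth and real, are controlled.

The fields $\tau_l\pm i\tau_k$, $k\neq l$, and $\nu\pm c\tau_k$ are coordinate fields, as one sees by composing $\Psi$ with a linear map. We have
\[
 (\alpha\pm\beta)(\alpha\pm\beta)^*=\alpha\alpha^*+\beta\beta^*\pm[\alpha,\beta].
\]
Rule (R) therefore controls the first two families in \eqref{generators}. For the third, use
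\[
 y_p[c\tau_k,\bar\nu]=2y_p\re[\bar c\tau_k,\nu]-y_p[\bar c\tau_k,\nu].
\]
The first term on the right has the form $y_p[\tau_k,v]$ with $v$ real.

For the last family, put $z=y_1+iy_2$. Choose a homogeneous quadratic polynomial $h(z,\bar z)$ with $h_{\bar z}=cy_p$. After shrinking the tube, the maps $(z,s)\mapsto\Psi(z\pm h,s)$ are charts for $\mathcal U$. Since $\Psi=F+\frac12(\bar z\nu+z\bar\nu)$, their coordinate fields are
\[
 \zeta_\pm=(1\pm\overline{h_z})\nu\pm h_{\bar z}\bar\nu+O(|y|^2).
\]
Hence
\[
 \zeta_\pm\zeta_\pm^*=(1\pm2\re h_z)\nu\nu^*\pm y_p[c\bar\nu,\nu]+O(|y|^2).
\]
The sum of these two fields is controlled. By (R), so is $y_p[c\bar\nu,\nu]$.

\smallskip
\noindent\emph{Conclusion.}
Expand $A=\sum a_{\alpha\beta}\,\alpha\beta^*$, where $\alpha,\beta$ range over the basis $\nu,\tau_1,\dots,\tau_m,\bar\nu$ of $\mathbb C^n$. We have $\nu^*\bar\nu=0$, $\bar\nu^*\bar\nu=2$ and $\tau_k^*\bar\nu=O(|y|)$. The first condition in \eqref{nullcond} gives $a_{\alpha\bar\nu}=O(|y|)$ for all $\alpha$. Then $\bar\nu^*A\bar\nu=4a_{\bar\nu\bar\nu}+O(|y|^2)$, and the second condition gives $a_{\bar\nu\bar\nu}=O(|y|^2)$. By Taylor's formula, $A$ is a combination of $\nu\nu^*$, the fields \eqref{generators} and the fields $y_py_q\bar\nu\bar\nu^*$. The coefficients are real, with $C^2$ norm at most $C\|A\|_{C^4}$. This proves the proposition.
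\end{proof}

\subsection{A variational form of the conditions}

Since $Ju$ is closed, \eqref{nullcond} is needed only up to an exact form. For $A=S-i\Omega$ and a closed oriented $m$-manifold $\Sigma\subset\R^n$, put
\begin{equation}\label{GA}
 G_A(\Sigma)=\frac12\int_\Sigma\bar\nu_\Sigma^*A\bar\nu_\Sigma\,d\mathcal H^m
 =\frac12\int_\Sigma S:P_\Sigma^\perp\,d\mathcal H^m-\langle\Omega,\cur\Sigma\rangle .
\end{equation}
We say that $A$ is \emph{adapted} to $\Gamma$ if
\begin{itemize}
\item[(i)] at each point of $\Gamma$, $P^\perp SP^\perp$ is a multiple of $P^\perp$;
\item[(ii)] $G_A$ vanishes on each component of $\Gamma$;
\item[(iii)] the first variation of $G_A$ at $\Gamma$ is zero.
\end{itemize}

\begin{proposition}\label{adapted}
If $A$ is smooth and adapted to $\Gamma$, then $|\I[A]|\leq C\|A\|_{C^6}\D$.
\end{proposition}

\begin{proof}
Let $\star\Omega$ be the $m$-form such that $\star\Omega\wedge\beta=\frac12(\Omega:\beta)\,dx$ for every $2$-form $\beta=\frac12\beta_{kl}\,dx_k\wedge dx_l$. Then
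\begin{equation}\label{star}
 \langle\Omega,Ju\rangle=\int\star\Omega\wedge Ju,\qquad
 \langle\Omega,\cur\Sigma\rangle=\int_\Sigma\star\Omega,\qquad
 d(\star\Omega)=\iota_{V_\Omega}dx .
\end{equation}
Adding $d\alpha$ to $\star\Omega$, with $\alpha$ compactly supported, changes none of $\I[A]$, $G_A$ and $S$. We make two such changes. Let $\chi$ be a cut-off in the tube which equals one near $\Gamma$.

By (ii), the function $g=\frac12\bar\nu^*A\bar\nu$ has mean zero on each component of $\Gamma$. Solving a Poisson equation on $\Gamma$, we find an $(m-1)$-form $\alpha_0$ with $d\alpha_0=g\,\mathrm{vol}_\Gamma$ and $\|\alpha_0\|_{C^6}\leq C\|A\|_{C^6}$. After adding $d(\chi\Pi^*\alpha_0)$, we have $\bar\nu^*A\bar\nu=0$ on $\Gamma$. By (i), also $\nu^*A\bar\nu=\bar\nu^TS\bar\nu=0$. Thus $A\bar\nu$ is a complex tangent vector.

Next add $d(\chi\,y\cdot\Pi^*\alpha_1)$, where $\alpha_1$ is an $(m-1)$-form on $\Gamma$ with values in the normal bundle. On $\Gamma$ this is an arbitrary $m$-form with exactly one normal factor. It therefore adds to $\Omega$ a matrix $\sum_p(\nu_pX_p^T-X_p\nu_p^T)$, with arbitrary tangent vectors $X_1,X_2$. This changes $A\bar\nu$ by $i(X_1-iX_2)$. There is a unique choice of $\alpha_1$ for which $A\bar\nu=0$ on $\Gamma$. The $C^4$ norm of the new field is bounded by a multiple of the $C^6$ norm of the original one.

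Now that $A\bar\nu=0$ on $\Gamma$, the variations of the frame and of the volume element do not contribute to the first variation of \eqref{GA}. In the normal direction $v$ this variation equals $\frac12\int_\Gamma\bar\nu^*(\partial_vA)\bar\nu$. By (iii), the second condition in \eqref{nullcond} holds, and Proposition~\ref{null} applies.
\end{proof}

\section{Test fields adapted to the flow}\label{testsection}

We now construct fields $\Phi$ for which $\mathsf Q\Phi$, defined in \eqref{Qdef}, is adapted to $\Gamma_t$ at every time.

\subsection{The linearised flow}

Let $\mathrm{II}_{kl}$ be the second fundamental form in an orthonormal tangent frame. The variation of $H$ in a normal direction $\xi$ has normal part
\[
 \mathscr L\xi=\Delta^\perp\xi+(\xi\cdot\mathrm{II}_{kl})\mathrm{II}_{kl},
\]
and $\mathscr L$ is symmetric on $L^2(\Gamma_t)$. The rotation $\JJ$ is parallel for the normal connection of any family of immersions. Writing $\nabla_t^\perp\xi=P^\perp\partial_t(\xi\circ F)$, the linearisation of \eqref{smcf} is therefore
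\begin{equation}\label{lin}
 \nabla_t^\perp\xi=\JJ\mathscr L\xi .
\end{equation}
The field $\JJ H$ is a solution, because $\nabla_t^\perp H=\mathscr L(\JJ H)$.

\begin{lemma}\label{linear}
For $t_1\in[0,T]$ and a smooth normal field $\xi_1$ on $\Gamma_{t_1}$, equation \eqref{lin} has a smooth solution on $[0,T]$ with $\xi(t_1)=\xi_1$ and
\[
 \sup_t\|\xi(t)\|_{C^{10}(\Gamma_t)}\leq C\|\xi_1\|_{C^{n+11}(\Gamma_{t_1})}.
\]
\end{lemma}

\begin{proof}
The operator $D=1-\Delta^\perp$ is self-adjoint and commutes with $\JJ$, and the volume element does not depend on $t$. So the term $\JJ\Delta^\perp\xi$ does not contribute to $\frac d{dt}\|D^N\xi\|_2^2$. The commutator $[\nabla_t^\perp,D^N]$ has order at most $2N$. Elliptic regularity gives $\big|\frac d{dt}\|D^N\xi\|_2^2\big|\leq C_N\|D^N\xi\|_2^2$.

The corresponding one-sided bound persists if we add $\pm\lambda\Delta^\perp\xi$ to \eqref{lin}, with the sign that is dissipative in the chosen time direction. Letting $\lambda\downarrow0$ gives a smooth solution. Take $2N\in\{n+10,n+11\}$ and use the Sobolev embedding.
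\end{proof}

By \eqref{star} and Cartan's formula, the first variation of $\Sigma\mapsto\langle\Omega,\cur\Sigma\rangle$ in the direction $v$ is
\begin{equation}\label{firstvar}
 \int_\Sigma\iota_v\iota_{V_\Omega}dx=\int_\Sigma\JJ V_\Omega\cdot v\,d\mathcal H^m .
\end{equation}

\begin{lemma}\label{critical}
Let $\Phi(x,t)$ be smooth and antisymmetric. On each component $\Gamma_t'$ of $\Gamma_t$,
\[
 G_{\mathsf Q\Phi}(\Gamma_t')=\frac d{dt}\langle\Phi,\cur{\Gamma_t'}\rangle .
\]
If the restriction of $P^\perp V_\Phi$ to $\Gamma_t$ solves \eqref{lin}, then $G_{\mathsf Q\Phi}$ has zero first variation at $\Gamma_t$.
\end{lemma}

\begin{proof}
Write $V=V_\Phi$. Since $\dv V=0$, we have $\nabla V:P_\Sigma^\perp=-\dv_\Sigma V$. The divergence theorem on $\Sigma$ gives
\[
 G_{\mathsf Q\Phi}(\Sigma)=\langle\partial_t\Phi,\cur\Sigma\rangle+\int_\Sigma V\cdot H .
\]
Let $\Sigma_t$ be any smooth family, with velocity $X$. By \eqref{firstvar} and $V\cdot H=\JJ V\cdot\JJ H$,
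\begin{equation}\label{defectidentity}
 G_{\mathsf Q\Phi}(\Sigma_t)=\frac d{dt}\langle\Phi,\cur{\Sigma_t}\rangle
 -\int_{\Sigma_t}\JJ V\cdot(X-\JJ H).
\end{equation}
This proves the first assertion.

For the second, let $v$ be a time-dependent normal field, and apply \eqref{defectidentity} to the family parametrised by $F+\lambda v$. The vector $X-\JJ H$ vanishes at $\lambda=0$, and its $\lambda$-derivative there has normal part $\nabla_t^\perp v-\JJ\mathscr Lv$. With $\xi=P^\perp V$, the derivative of \eqref{defectidentity} at $\lambda=0$ is
\[
 \frac d{dt}\int_{\Gamma_t}\JJ\xi\cdot v-\int_{\Gamma_t}\JJ\xi\cdot(\nabla_t^\perp v-\JJ\mathscr Lv)
 =\int_{\Gamma_t}(\JJ\nabla_t^\perp\xi+\mathscr L\xi)\cdot v .
\]
This vanishes by \eqref{lin}.
\end{proof}

\subsection{Cancellation of the normal strain}

Let $\chi=\chi(d)$ be smooth, with $0\leq\chi\leq1$, equal to one for $d\leq\delta/2$ and to zero for $d\geq\delta$.

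\begin{proposition}\label{testfields}
Let $a$ be a function on $\Gamma_t$ which is constant on each component and in time. Let $\xi$ be a smooth solution of \eqref{lin}, and let $K\in\R$. There is a smooth field $q$ of trace-free symmetric maps of the normal planes, independent of $K$ and $\delta$, such that
\begin{equation}\label{Phidef}
 \Phi=\chi^2\big(a+\JJ\xi\cdot y+y\cdot qy-K|y|^2\big)\,\omega
\end{equation}
has the following properties at every time. The field $\mathsf Q\Phi$ is adapted to $\Gamma_t$. On $\Gamma_t$,
\begin{equation}\label{Phitrace}
 \Phi=a\omega,\qquad P^\perp V_\Phi=a\JJ H+\xi .
\end{equation}
Finally, $\|\Phi\|_{C^8}+\|\mathsf Q\Phi\|_{C^6}\leq C(\|a\|_\infty+|K|+\|\xi(t)\|_{C^{10}})$.
\end{proposition}

\begin{proof}
We first check \eqref{Phitrace}, for any $q$. Let $\Sigma_\lambda$ be the normal graph of $\lambda v$ over $\Gamma_t$. The matrices $\omega\circ\Pi$ and $\omega_{\Sigma_\lambda}$ have the same norm and differ by $O(\lambda)$. Hence $\frac12(\omega\circ\Pi):\omega_{\Sigma_\lambda}=1+O(\lambda^2)$, and
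\[
 \langle\Phi,\cur{\Sigma_\lambda}\rangle=\int_{\Gamma_t}a+\lambda\int_{\Gamma_t}(\JJ\xi-aH)\cdot v+O(\lambda^2).
\]
Comparison with \eqref{firstvar} gives $\JJ V_\Phi=\JJ\xi-aH$, which proves \eqref{Phitrace}. Thus $P^\perp V_\Phi$ solves \eqref{lin}. Each component has constant volume, so Lemma~\ref{critical} gives (ii) and (iii).

We choose $q$ to obtain (i). Let $\tilde q$ be any smooth field of symmetric maps of the normal planes. Since $\omega=-\JJ$ as a matrix, the term $(y\cdot\tilde qy)\omega$ contributes $-2\JJ\tilde qy+O(d^2)$ to $V_\Phi$. On $\Gamma_t$ it therefore contributes
\[
 -2(\JJ\tilde q-\tilde q\JJ)
\]
to the normal block of $\nabla V_\Phi+(\nabla V_\Phi)^T$. This is zero when $\tilde q$ is a multiple of the identity, and equals $-4\JJ\tilde q$ when $\tilde q$ is trace-free.

Let $S_0$ be the trace-free part of the normal block for $q=0$ and $K=0$. Then $q=-\frac14\JJ S_0$ is symmetric and trace-free, and it gives (i) for every $K$. The field $S_0$ is linear in $(a,\xi)$ and involves at most two derivatives of $\xi$. By \eqref{lin}, a time derivative costs two spatial derivatives. The stated bound follows.
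\end{proof}

We can now fix the function $f$ of Section~\ref{relativesection}. Take $a=1$ and $\xi=0$, let $q$ be the corresponding field, and put $K=1+\sup|q|$. Choose $\delta$ so small that $2K\delta^2\leq\frac12$, and set
\[
 f=\chi^2\big(1+y\cdot qy-K|y|^2\big).
\]
On the support of $\chi$ the second factor lies between $\frac12$ and $1-d^2$. Hence $f$ is the square of a smooth function and satisfies \eqref{fhyp}. The field $\Phi^0=f\omega$ has the form \eqref{Phidef}.

\section{Stability for the full problem}\label{fullsection}

We first record the properties of dissipative solutions that we use, and then prove Theorem~\ref{main}.

\subsection{Dissipative solutions}

\begin{lemma}\label{solutions}
\textup{(a)} A dissipative solution satisfies $E_\epsilon(u(t))\leq E_\epsilon(u_0)$ for every $t$. The function $t\mapsto\langle\Phi,Ju\rangle$ in \eqref{vorticityeq} is Lipschitz on $[0,T]$, and
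\begin{equation}\label{continuity}
 \Lambda\partial_t|u|^2+2\dv j(u)=0 .
\end{equation}

\textup{(b)} A distributional solution in $C([0,T];L^2_{\rm loc})\cap L^6_{\rm loc}(\R^n\times[0,T])$ with $E_\epsilon(u(t))\leq E_\epsilon(u_0)<\infty$ is dissipative with $\mathsf D=0$.

\textup{(c)} Every $u_0\in1+C_c^\infty(\R^n)$ is the datum of a dissipative solution.
\end{lemma}

For $n=3$, every finite-energy datum has a unique global solution which is continuous in the energy space, and this solution conserves $E_\epsilon$ \cite{G06}. By the Sobolev embedding, (b) applies to it.

\begin{proof}
(a) The energy bound extends to all $t$ by lower semicontinuity. Hence $\nabla u$ is weakly continuous in $L^2$, and $j(u)$ is continuous in distributions. The right-hand side of \eqref{vorticityeq} is bounded, which gives the Lipschitz property. Locally, $u$ is bounded in $H^1\cap L^4$ and $\partial_tu$ is bounded in the dual space. We may thus pair \eqref{gp} with a cut-off multiple of $iu$, and obtain \eqref{continuity}.

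(b) Let $N=\epsilon^{-2}(1-|u|^2)u\in L^2_{\rm loc}$, and let $u_\lambda,N_\lambda$ be mollifications in $x$. Direct differentiation gives
\[
 \Lambda\partial_tj(u_\lambda)=-2\dv M(u_\lambda)-2\re(\overline{N_\lambda}\nabla u_\lambda)+\nabla h_\lambda
\]
for a scalar $h_\lambda$. Test with the divergence-free field $V_\Phi$ and let $\lambda\to0$. The limit $\re(\overline N\nabla u)=-\nabla p_\epsilon(u)$ is a gradient, and \eqref{vorticityeq} follows.

(c) For $\ell\geq2$, replace the nonlinearity by $\epsilon^{-2}(1-\min\{|u|^2,\ell\})u$. This is globally Lipschitz and vanishes at $u=1$. The modified equation has a solution $u_\ell\in1+C([0,T];H^2)$, which conserves the modified energy and, as in (b), satisfies \eqref{vorticityeq} with $\mathsf D=0$. For large $\ell$ that energy equals $E_\epsilon(u_0)$. It bounds $u_\ell$ in $L^\infty_tH^1_{\rm loc}$ and the nonlinearity in $L^\infty_tL^{4/3}_{\rm loc}$.

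By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];L^2_{\rm loc})$ to a solution $u$ of \eqref{gp}. Along a further subsequence, $M(u_\ell)-M(u)$ and $M(u_\ell-u)\geq0$ have a common weak limit as measures. The energy bound shows that it has the form $\mathsf D_t\,dt$. Passing to the limit gives \eqref{vorticityeq}, and Fatou's lemma for the potential gives \eqref{energyineq}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $\eta_*=\eta+\Lambda^{-1}$.

\smallskip
\noindent\emph{The relative energy.}
Define
\[
 \mathcal F(t)=\frac{E_\epsilon(u_0)}\Lambda-\langle\Phi^0(t),Ju(t)\rangle+\frac{C_0E_\epsilon(u_0)}{\Lambda^2}.
\]
Then $0\leq\D_t(u(t))\leq\mathcal F(t)$ for every $t$. By \eqref{energyineq}, also $\tr\mathsf D_t(\R^n)\leq2\Lambda\mathcal F(t)$ for almost every $t$. Let $\Phi$ be any field from Proposition~\ref{testfields}. Identity \eqref{vorticityeq} and Proposition~\ref{adapted} give, for almost every $t$,
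\begin{equation}\label{key}
 \Big|\frac d{dt}\langle\Phi,Ju\rangle\Big|
 \leq|\I[\mathsf Q\Phi]|+\frac C\Lambda\|\mathsf Q\Phi\|_\infty\tr\mathsf D_t(\R^n)
 \leq C\|\mathsf Q\Phi\|_{C^6}\mathcal F(t).
\end{equation}
Taking $\Phi=\Phi^0$, we obtain $|\mathcal F'|\leq C\mathcal F$. Since $\Phi^0(0)=\omega$ on $\Gamma_0$, hypothesis \eqref{hyp} gives $\mathcal F(0)\leq C\eta_*$. By Gronwall's inequality,
\begin{equation}\label{gronwall}
 \D_t(u(t))\leq\mathcal F(t)\leq C\eta_*\qquad\text{on }[0,T].
\end{equation}
Lemma~\ref{basic} now gives \eqref{mainlocal}.

\smallskip
\noindent\emph{The Jacobian.}
Fix $t_1\in[0,T]$ and a smooth antisymmetric $\Omega$ with $\|\Omega\|_{C^{n+12}}\leq1$. On each component of $\Gamma_{t_1}$, let $a$ be the mean of $\frac12\Omega:\omega$. Let $\xi$ solve \eqref{lin} with
\[
 \xi(t_1)=P^\perp V_\Omega-a\JJ H,
\]
and let $\Phi$ be given by \eqref{Phidef} with $K=0$. By Lemma~\ref{linear} and Proposition~\ref{testfields}, $\|\Phi\|_{C^8}+\|\mathsf Q\Phi\|_{C^6}\leq C$ on $[0,T]$.

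The Hermitian field $i(\Omega-\Phi(t_1))$ is adapted to $\Gamma_{t_1}$. Indeed, (i) holds because its real part is zero, (ii) holds by the choice of $a$, and (iii) holds by \eqref{firstvar} and \eqref{Phitrace}. We use in turn Proposition~\ref{adapted}, estimate \eqref{key} and hypothesis \eqref{hyp}, together with \eqref{gronwall}:
\begin{align*}
 \langle\Omega,Ju(t_1)\rangle
 &=\langle\Phi(t_1),Ju(t_1)\rangle+O(\eta_*)\\
 &=\langle\Phi(0),Ju_0\rangle+O(\eta_*)
 =\pi\int_{\Gamma_0}\vartheta a\,d\mathcal H^m+O(\eta_*).
\end{align*}
Each component has constant volume, so the last integral equals $\langle\Omega,\vartheta\cur{\Gamma_{t_1}}\rangle$. This bounds the first term in \eqref{mainrate}.

\smallskip
\noindent\emph{The energy density.}
Let $\phi$ be a scalar function with $\|\phi\|_{C^{n+12}}\leq1$. By \eqref{A0},
\[
 \frac1\Lambda\int\phi\,e_\epsilon(u)=\langle\phi\Phi^0,Ju\rangle+\I[\phi A^0]+\frac1\Lambda\int\phi\,p_\epsilon(u).
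\]
Since $A^0\bar\nu=(1-f)\bar\nu$ in the tube, $\phi A^0$ satisfies \eqref{nullcond}. The last two terms are therefore $O(\eta_*)$. By the preceding step, the first term is $\pi\int_{\Gamma_t}\vartheta\phi+O(\eta_*)$. This completes the proof of \eqref{mainrate}.

\smallskip
\noindent\emph{The current.}
Let $\phi$ be as in \eqref{mainBS}, and let $h=\Delta^{-1}\phi$ be its Newtonian potential. Then
\[
 \phi=V_\Omega+\nabla g,\qquad\Omega_{lk}=\partial_kh_l-\partial_lh_k,\qquad g=\dv h .
\]
The fields $\Omega$, $g$ and all their derivatives are $O((1+|x|)^{1-n})$, so they lie in $L^2\cap L^\infty$. The last estimate in \eqref{pointwise} holds in any dimension and shows that $j(u)\in L^2+L^1$. We may therefore integrate by parts. By \eqref{continuity},
\[
 \iint j(u)\cdot\phi=2\int_0^T\langle\Omega,Ju\rangle\,dt+\frac\Lambda2\iint(1-|u|^2)\,\partial_tg .
\]
The last term is $O(\epsilon\Lambda^{3/2})$. On the other hand, Fubini's theorem gives
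\[
 \int j_\Gamma\cdot\phi\,dx=-2\pi\int_{\Gamma_t}\vartheta\,\omega_{kl}\partial_kh_l
 =2\pi\langle\Omega,\vartheta\cur{\Gamma_t}\rangle .
\]
Thus \eqref{mainBS} follows from \eqref{mainrate}. \qed

\section{Well-prepared data and optimality}\label{datasection}

\subsection{Proof of Theorem \ref{conjecture}}

(a) By \eqref{crudeRn} and \eqref{wp}, the Jacobians $Ju_{0,\epsilon}$ are bounded in the dual of $C^1$. The test fields defining $\|\cdot\|_{\rm in}$ form a precompact subset of $C^1$, so the convergence in \eqref{wp} is uniform over them. Hence \eqref{hyp} holds with $\eta=\eta_\epsilon\to0$, and Theorem~\ref{main} applies.

(b) In the tube around $\Gamma_0$, let $\alpha$ be the one-form dual to $\JJ y/|y|^2$. Then $|\alpha|=1/d$, and in the chart \eqref{chart}
\[
 \alpha=d\arg(y_1+iy_2)+\nu_2\cdot d\nu_1 .
\]
Therefore $2\pi\cur{\Gamma_0}-d(\chi\alpha)$ is a smooth closed two-form with compact support. Since $n\geq3$, the Poincar\'e lemma with compact supports shows that it equals $d\beta$ for some $\beta\in C_c^\infty$.

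The form $\gamma=\chi\alpha+\beta$ satisfies $d\gamma=2\pi\cur{\Gamma_0}$. By Stokes' theorem, its periods in $\R^n\setminus\Gamma_0$ are $2\pi$ times linking numbers. Hence $\gamma=j(v)$ for a smooth map $v:\R^n\setminus\Gamma_0\to S^1$ which equals one outside a ball. Put $u_{0,\epsilon}=\varrho(d/\epsilon)v$, where $\varrho$ is smooth, vanishes on $[0,1]$ and equals one on $[2,\infty)$.

We have $|\gamma|\leq d^{-1}+C$, and the volume element of the tube is $(1+O(d))\,dy\,d\mathcal H^m$. This gives the energy bound in \eqref{gooddata}. Also $\|j(u_{0,\epsilon})-\gamma\|_{L^1}\leq C\epsilon$, which gives the bound for the Jacobian. Lemma~\ref{solutions}(c) supplies the solutions. \qed

\subsection{Proof of Theorem \ref{sharp}}

Under \eqref{smcf}, a round $m$-sphere of radius $R$ translates with speed $m/R$ orthogonally to its hyperplane. The direction is determined by its orientation.

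(a) We use the fact that the factor $\Lambda$ in \eqref{gp} is not scale invariant. Let $\Gamma_t$, $0\leq t\leq2$, be a flow of unit spheres, and let $u_\epsilon$ be the solutions from Theorem~\ref{conjecture}(b). Choose $\Omega\in C_c^\infty$ with $\pi\langle\Omega,\cur{\Gamma_t}\rangle=t$ on $[0,2]$. For fixed $0<\mu<1$, the function
\[
 u_\epsilon^\mu(x,t)=u_\epsilon\Big(\frac x\mu,\frac{\Lambda_\epsilon\,t}{\mu^2\Lambda_{\mu\epsilon}}\Big),
 \qquad0\leq t\leq2\mu^2,
\]
is a dissipative solution with parameter $\mu\epsilon$. It is associated with the flow $\Gamma_t^\mu=\mu\Gamma_{t/\mu^2}$. Its initial energy is at most
\[
 \pi|\Gamma_0^\mu|\,(\Lambda_{\mu\epsilon}+\log\mu)+C\mu^m .
\]
Since $|\Gamma_0^\mu|=\mu^m|\Gamma_0|$, hypothesis \eqref{hyp} holds with $\eta=O(\epsilon)$ for all sufficiently small $\mu$.

At the time $t=\mu^2\Lambda_{\mu\epsilon}/\Lambda_\epsilon$, which lies in $[0,2\mu^2]$ for small $\epsilon$,
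\[
 \big\langle\Omega(\cdot/\mu),Ju_\epsilon^\mu(t)-\pi\cur{\Gamma_t^\mu}\big\rangle
 =\mu^m\Big(\langle\Omega,Ju_\epsilon(1)\rangle-1+\frac{\log\mu}{\Lambda_\epsilon}\Big).
\]
The right-hand side can be $o(\Lambda_\epsilon^{-1})$ for at most one value of $\mu$. Any other small $\mu$ proves (a).

(b) Add to $\Gamma_0$ two concentric spheres in one hyperplane, with opposite orientations and radii $R$ and $(1+1/i)R$. Choose $R$ so that their total volume is at most $\eta/(2\pi)$ for all $i\geq1$. Place them so far away that they do not meet $\Gamma_t$ for $t\leq T$. The two spheres move on disjoint cylinders, so the union is a smooth embedded flow $\Gamma_t^i$.

By Theorems~\ref{main} and~\ref{conjecture}(b), we may choose $\epsilon_i<1/i$ and a solution $u_i$ which satisfies the required energy bound and
\[
 \sup_t\|Ju_i(t)-\pi\cur{\Gamma_t^i}\|_{\rm w}\leq1/i .
\]
As $i\to\infty$, the currents of the two added spheres cancel at $t=0$. For $t>0$ they converge to the currents of two disjoint spheres, whose centres are at distance $2mt/R$. This proves (b). \qed

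\end{document}
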